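\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
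\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cone}{cone}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stability conditions for K\"ahler classes]{Bridgeland stability conditions with respect to a K\"ahler polarisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using holomorphic vector bundles with coefficients in a finite von Neumann algebra, we show that every sufficiently large multiple of an arbitrary K\"ahler class on a complex projective manifold defines a Bridgeland stability condition with the expected large volume central charge.
\end{abstract}

\maketitle

\section{Introduction}

Stability conditions on derived categories were introduced by Bridgeland \cite{Bri07} as a categorical counterpart of K\"ahler structures. From the beginning it has been expected that each sufficiently large K\"ahler class $\omega$ on a projective manifold $X$ determines a stability condition on $D^b(X)$ with central charge
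\[
Z_\omega(E)=-\int_X e^{-i\omega}\ch(E),
\]
possibly corrected by a characteristic class of $X$. On surfaces such stability conditions come from the Bogomolov inequality \cite{Bri08,AB}, and on threefolds the search for them led to the conjecture of Bayer--Macr\`i--Toda \cite{BMT}. In arbitrary dimension, the existence of stability conditions was recently proved by Chunyi Li \cite{Li}. His stability conditions have proper moduli spaces \cite{LLL}, satisfy the full support property \cite{Che}, and their moduli spaces are even projective \cite{MY}. For threefolds with trivial canonical bundle, the exact large volume charges of real ample classes are realised in \cite{OAI}.

These higher-dimensional constructions all start from an ample class. However, as soon as $H^{1,1}(X,\R)$ is larger than the real N\'eron--Severi space, a general K\"ahler class is not a limit of ample ones. The difference is visible numerically: if $X$ has Picard rank one and $\omega$ is not algebraic, then by the Hodge index theorem the numbers $\omega^{n-k}\cdot\ch_k(E)$ are not those of any real ample class. The discrepancy occurs in the leading terms of $Z_{t\omega}$, so it does not become small for large $t$. For coherent sheaves, Greb and Toma \cite{GT} constructed moduli spaces in rank two with respect to an arbitrary K\"ahler polarisation; see \cite{GRT,Joy,MPT} for related and more general results. For complexes the problem is more basic, since the notion of stability itself has to be constructed. We solve it in this paper.

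Let $\cR\subset H^*(X,\R)$ be the subalgebra generated by $H^{1,1}(X,\R)$ and by the classes of subvarieties, and let $\cR_+$ be its part of positive degree. For $E\in D^b(X)$ let $v(E)\in\cR^*$ be the functional $a\mapsto\int_Xa\ch(E)$. Fix norms on these spaces and a classical generator $G$ of $D^b(X)$.

\begin{thm*}
Let $X$ be a complex projective manifold and let $\omega\in H^{1,1}(X,\R)$ be any K\"ahler class. There are $t_0,\varepsilon>0$ such that for all $t\ge t_0$ and all $\gamma\in\cR_+\otimes\C$ with $|\gamma|\le\varepsilon t$ there is a locally finite stability condition $\sigma_{t,\gamma}$ on $D^b(X)$, depending continuously on $(t,\gamma)$, with central charge
\[
Z_{t,\gamma}(E)=-\int_X e^{\gamma-it\omega}\ch(E).
\]
All skyscraper sheaves are $\sigma_{t,\gamma}$-stable of phase one. Moreover, there is a constant $C=C(t,\gamma)$ such that every $\sigma_{t,\gamma}$-semistable object $E$ satisfies
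\begin{equation}\label{eq:support}
|v(E)|+\sum_q\dim\Ext^q(G,E)\le C\,|Z_{t,\gamma}(E)|.
\end{equation}
\end{thm*}

The class $\gamma$ may contain a $B$-field and the logarithm of the Todd class, of its square root, or of the Gamma class. For $\gamma=\log\td(X)$ the central charge is $-P^\omega_E(-it)$, where $P^\omega_E$ is the Hilbert polynomial with respect to $\omega$ used in \cite{GT}. Inequality \eqref{eq:support} contains the support property with respect to $v$ and the mass--Hom bound of Halpern-Leistner and Robotis. We use $v$ because it is not known in general that $Z_\omega(E)$ depends only on the numerical class of $E$. If numerical and homological equivalence agree on $X$, for instance if $\dim X\le4$, then $\sigma_{t,\gamma}$ is numerical with full support, and by \cite{HLR} its semistable objects of fixed class and phase have a proper good moduli space.

We do not obtain an effective value of $t_0$. We also use the projectivity of $X$ in an essential way, so the corresponding question for general compact K\"ahler manifolds is not settled here.

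The idea of the proof is to supply the missing ample line bundle. After extending scalars from $\C$ to a II$_1$ factor, every small K\"ahler class $\eta$ has a holomorphic vector bundle with Chern character $e^\eta$. Tensoring with such bundles essentially increases phases. By the Cauchy--Riemann equations, masses then essentially increase when the polarisation grows in a K\"ahler direction. Markov's inequality for polynomials turns this monotonicity into the support property needed to continue the deformation, and so we can pass from an ample class to $t\omega$. At the end we return to complex coefficients by a descent argument.

\subsection*{Structure of the paper}
Section~\ref{sect:basic} introduces derived categories with von Neumann coefficients and the deformation theory of stability on them. In Section~\ref{sect:bundles} we construct bundles with prescribed transcendental Chern character and study their Hilbert polynomials. The stability conditions with coefficients are built in Section~\ref{sect:construction}. In Section~\ref{sect:properties} we descend them to $D^b(X)$ and finish the proof of the Theorem.

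\section{Basic notions and deformation theory}\label{sect:basic}

\subsection{Conventions}
Throughout, $X$ is a connected projective manifold of dimension $n\ge1$ with a very ample line bundle $\cO(1)$, and $Y$ denotes an auxiliary projective manifold. Functors between derived categories are derived. The letter $C$ stands for constants that do not depend on the objects under consideration.

A \emph{factor} is a von Neumann factor of type II$_1$, with normalised trace $\tr$. We recall some facts about the algebra of operators affiliated with a factor, see \cite{Ber} and \cite[Chapters 6 and 8]{Lue}. It is von Neumann regular and self-injective on both sides. Its finitely generated projective right modules, which we call \emph{finite}, form a semisimple abelian category. They are classified by their dimension, a non-negative real number. The dimension of an arbitrary module is the supremum of the dimensions of its finite submodules. It is additive in exact sequences and continuous along increasing unions. Every submodule of a finite module lies in a unique finite submodule of the same dimension, its closure.

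We fix a factor $M_0$, to be specified in Section~\ref{subsect:hilbert}, and an uncountable set $I$ whose elements we call \emph{slots}. For $J\subset I$ let $M_J$ be the tracial tensor product of copies of $M_0$ indexed by $J$, and let $\cU_J$ be its algebra of affiliated operators. Put $M=M_I$ and $\cU=\cU_I$. Then $\cU$ is the union of the $\cU_J$ with $J$ countable. The group $\fS$ of all permutations of $I$ acts on $\cU$. For countable $J$, the pointwise stabiliser $\fS_J$ of $J$ has fixed ring $\cU_J$.

\subsection{Complexes with coefficients}
Consider the derived category of quasi-coherent right $\cO_Y\otimes_\C\cU$-modules. Let $\cD(Y)$ be its thick subcategory generated by the objects $E\otimes\cU$ with $E\in D^b(Y)$. Any finite diagram in $\cD(Y)$ is defined over $\cU_J$ for some countable $J$.

A long resolution of the diagonal provides finitely many integers $a_l$ and vector bundles $R_l$, $l\ge0$, such that every complex $F$ is a direct summand of an iterated extension of the objects
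\begin{equation}\label{eq:diagonal}
\cO(-a_l)\otimes R\Gamma(R_l\otimes F)[l].
\end{equation}
Hence $F$ belongs to $\cD(Y)$ if and only if $\bigoplus_q\Ext^q(G,F)$ is a finite module, where $G$ is a classical generator of $D^b(Y)$. We write $\|F\|$ for the dimension of this module. It is subadditive in triangles and vanishes only for $F=0$. A change of $G$ alters it by a bounded factor.

The ambient category is equivalent to the derived category of dg modules over $\RHom(G,G)\otimes\cU$. In these terms the exact functor $F^\vee=\Hom_\cU(F,\cU)$ identifies the opposite of $\cD(Y)$ with the analogous category for the opposite factor. The following lemma will replace noetherian arguments.

\begin{lemma}[Limits]\label{lem:limits}
Let $F_1\to F_2\to\cdots$ be a sequence in $\cD(Y)$ such that $\Ext^q(G,F_k)=0$ for $q$ outside a fixed interval and $\sum_k\|\cone(F_k\to F_{k+1})\|<\infty$. Then there are $F\in\cD(Y)$ and compatible morphisms $F_k\to F$ such that $\|\cone(F_k\to F)\|\to0$ and $\RHom(F,B)=R\lim\RHom(F_k,B)$ for all $B\in\cD(Y)$.
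\end{lemma}

\begin{proof}
A module $L$ of finite dimension contains a countable direct sum $L'$ of finite modules with $\dim L/L'=0$. So $L^\vee=L'^\vee$. Since $M$ is a factor, the summands of $L'$ can be represented by mutually orthogonal projections in one matrix algebra over $M$. Their sum represents $L'^\vee$. Thus $L^\vee$ is finite, of the same dimension as $L$.

Now take for $F$ the bidual of the homotopy colimit of the $F_k$. By the above it lies in $\cD(Y)$, and $\|\cone(F_k\to F)\|\le\sum_{l\ge k}\|\cone(F_l\to F_{l+1})\|$. The last assertion holds because $B=B^{\vee\vee}$.
\end{proof}

\subsection{Stability structures}
An object of $\cD(Y)$ may have a continuum of phases, so we formulate stability in terms of t-structures.

\begin{defi}\label{def:structure}
A \emph{stability structure} $\sigma$ on $\cD(Y)$ consists of a homomorphism $Z\colon K_0(\cD(Y))\to\C$ and of aisles $\cD^{\ge\phi}$, $\phi\in\R$, of bounded t-structures, decreasing in $\phi$, with $\cD^{\ge\phi+1}=\cD^{\ge\phi}[1]$. Write $\cD^{<\phi}$ for the right orthogonal of $\cD^{\ge\phi}$ and put $\cP[a,b)=\cD^{\ge a}\cap\cD^{<b}$. We require that, for $b-a\le\frac12$, every non-zero $F\in\cP[a,b)$ satisfies
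\[
Z(F)\in\R_{>0}\,e^{i\pi[a,b)}\qquad\text{and}\qquad\|F\|\le C|Z(F)|.
\]
\end{defi}

We say that the objects of $\cP[a,b)$ have \emph{width} at most $b-a$. The truncation functors $\tau_{\ge\phi}$ and $\tau_{<\phi}$ subdivide any object into pieces of arbitrarily small width. Therefore it suffices to check the requirement for small widths, and it then holds for any fixed width less than one. By Serre duality, the objects $F$ of a given $\cP[a,b)$ have $\Ext^q(G,F)=0$ outside a fixed interval.

The \emph{mass} $m(F)$ is the supremum of $\sum|Z(F_j)|$ over all subdivisions of $F$ into pieces $F_j$. Put $h_\phi(F)=\Im\bigl(e^{-i\pi\phi}Z(\tau_{<\phi+1}\tau_{\ge\phi}F)\bigr)$. Passing to fine subdivisions gives
\[
m(F)=\frac\pi2\int_\R h_\phi(F)\,d\phi .
\]
The function $h_\phi$ is a non-negative additive function on a heart, composed with the cohomology functor. Hence $h_\phi$ and $m$ are subadditive in triangles and additive on direct sums. Clearly $h_\phi\le m$ and $|Z|\le m$, while $|Z(F)|\ge\cos(\pi w/2)\,m(F)$ if $F$ has width at most $w<1$.

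If $F$ and a finite module $L$ are defined over disjoint sets of slots, then additivity in $L$ gives $m(F\otimes L)=m(F)\dim L$. Together with \eqref{eq:diagonal}, this shows that
\begin{equation}\label{eq:mass}
C^{-1}\|F\|\le m(F)\le C\|F\|.
\end{equation}
The distance $d(\sigma,\sigma')$ is the infimum of all $d\ge0$ such that $\cD^{\ge\phi+d}\subset\cD'^{\ge\phi}\subset\cD^{\ge\phi-d}$ for every $\phi$. The next lemma is the analogue of \cite[Lemma 6.4]{Bri07}.

\begin{lemma}[Uniqueness]\label{lem:unique}
If $Z=Z'$ and $d(\sigma,\sigma')<1$, then $\sigma=\sigma'$.
\end{lemma}

\begin{proof}
Choose $d$ with $d(\sigma,\sigma')<d<1$. Let $F\in\cD^{\ge\phi}$ and let $A\to F\to B$ be its $\sigma'$-truncation at $\phi$. Then $B\in\cP'[\phi-d,\phi)$. Since $A[1]\in\cD^{\ge\phi}$, we also have $B\in\cP[\phi,\phi+d)$. The two conditions on $Z(B)$ force $B=0$. We conclude by symmetry.
\end{proof}

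We need a version of Bridgeland's deformation theorem \cite[Theorem 7.1]{Bri07} that allows large deformations and uses no finite length hypothesis.

\begin{prop}[Deformation]\label{prop:deformation}
Let $\sigma$ be a stability structure and $Z'\colon K_0(\cD(Y))\to\C$ a homomorphism. Suppose there are $\theta<\frac12$ and $\delta>0$ such that for all $a\in\R$ and all non-zero $F\in\cP[a-\delta,a+\delta)$ we have
\[
|\arg(e^{-i\pi a}Z'(F))|<\pi\theta\qquad\text{and}\qquad C^{-1}\|F\|\le|Z'(F)|\le C\|F\|.
\]
Put $\cA_\phi=\cP[\phi-\frac12,\phi+\frac12)$ and $\deg_\phi=\Im(e^{-i\pi\phi}Z')$. Let $\cT_\phi\subset\cA_\phi$ consist of the objects all of whose quotients have $\deg_\phi\ge0$, and let $\cF_\phi\subset\cA_\phi$ consist of those all of whose non-zero subobjects have $\deg_\phi<0$. Then the extension closures
\[
\cD'^{\ge\phi}=\langle\cD^{\ge\phi+1/2},\cT_\phi\rangle,\qquad\cD'^{<\phi}=\langle\cF_\phi,\cD^{<\phi-1/2}\rangle
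\]
define a stability structure $\sigma'$ with central charge $Z'$, and $d(\sigma,\sigma')\le\theta$.
\end{prop}

\begin{proof}
Fix $\phi$ and write $\deg=\deg_\phi$. Subdivision shows that non-zero objects of $\cP[\phi+\theta,\phi+\frac12)$ have positive degree, so they lie in $\cT_\phi$. Likewise $\cP[\phi-\frac12,\phi-\theta)\subset\cF_\phi$. Put $\cB=\cP[\phi-\theta,\phi+\theta)$. The additive function $\ell=\Re(e^{-i\pi\phi}Z)$ is non-negative on $\cA_\phi$, and it is comparable to $\|\cdot\|$ on $\cB$. In Steps 1 and 2 we fix $E\in\cB$ and take subobjects in $\cA_\phi$.

\emph{Step 1: chains of subobjects.} We claim that an increasing sequence of subobjects $F_k\subset E$ with $F_k\in\cB$ has a supremum $\bar F$, and that $\deg\bar F\ge\limsup\deg F_k$.

The quotients $F_{k+1}/F_k$ lie in $\cP[\phi-\theta,\phi+\frac12)$, which has width less than one, and $Z(F_k)$ is bounded. Hence $\sum\|F_{k+1}/F_k\|<\infty$. Let $F$ be the limit given by Lemma~\ref{lem:limits}. It lies in $\cD^{\ge\phi-\theta}$, and $\Hom(F,B)=\lim\Hom(F_k,B)$ for $B\in\cA_\phi$. So the image $\bar F$ of $\tau_{<\phi+1/2}F\to E$ is the supremum of the $F_k$. The object $\bar F/F_k$ is a quotient of $\tau_{<\phi+1/2}\cone(F_k\to F)$, whence $\ell(\bar F/F_k)\to0$ by \eqref{eq:mass}. It also lies in $\cP[\phi-\theta,\phi+\frac12)$, where $\deg\ge-C\ell$. This proves the claim. Dually, a decreasing sequence $F_k\subset E$ with $E/F_k\in\cB$ has an infimum of degree at least $\limsup\deg F_k$.

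\emph{Step 2: the torsion pair.} Replacing a subobject $F\subset E$ by $\tau_{\ge\phi-\theta}F\in\cB$ does not decrease its degree. So the supremum $D$ of the degrees of subobjects is finite, and we can choose $F_k\in\cB$ with $\deg F_k\ge D-2^{-k}$. From $\deg(F+F')\ge\deg F+\deg F'-D$ and Step 1 we see that $F'_k=\sup_{l\ge k}(F_k+\dots+F_l)$ has degree at least $D-2^{1-k}$. Enlarge $F'_k$ to the preimage of $\tau_{\ge\phi+\theta}(E/F'_k)$. The resulting sequence is still decreasing, and by Step 1 its infimum has degree $D$.

Subobjects of degree $D$ are closed under sums. They lie in $\cB$, and so do the quotients of $E$ by them. Hence $\ell$ is strictly monotone on them, and by Step 1 there is a largest one, say $F$. Then $F\in\cT_\phi$ and $E/F\in\cF_\phi$. In view of the first paragraph, $(\cT_\phi,\cF_\phi)$ is a torsion pair in $\cA_\phi$. Its tilt is the asserted t-structure, and $\cD^{\ge\phi+\theta}\subset\cD'^{\ge\phi}\subset\cD^{\ge\phi-\theta}$.

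\emph{Step 3: positivity.} We claim that if $|\phi-\psi|$ is small and $0\ne K\in\cT_\psi\cap\cF_\phi$, then $\psi<\phi$, $Z'(K)\in\R_{>0}e^{i\pi[\psi,\phi)}$ and $\|K\|\le C|Z'(K)|$.

We may assume that $\delta$ is small. Put $x_j=\phi+j\delta$, let $K_j$ be the piece of $K$ in $\cP[x_j,x_{j+1})$, and set $w_j=e^{-i\pi\phi}Z'(K_j)$. Only indices with $|j\delta|\le\theta+|\phi-\psi|+\delta<\frac12$ occur. With $t_j=\tan(\pi j\delta)$, the hypothesis gives
\[
\Re w_j+t_j\Im w_j=\frac{\Re(e^{-i\pi x_j}Z'(K_j))}{\cos(\pi j\delta)}\ge c\|K_j\|
\]
for some $c>0$. Summation by parts yields
\[
\sum_jt_j\Im w_j=\sum_{j>0}(t_j-t_{j-1})\deg_\phi(\tau_{\ge x_j}K)-\sum_{j\le0}(t_j-t_{j-1})\deg_\phi(\tau_{<x_j}K).
\]
Here $\deg_\phi(\tau_{\ge x_j}K)\le0$ and $\deg_\psi(\tau_{<x_j}K)\ge0$. So the right side is at most $C|\phi-\psi|\sum\|K_j\|$. For small $|\phi-\psi|$ we obtain $\Re(e^{-i\pi\phi}Z'(K))\ge\frac c2\|K\|$. As $\deg_\phi K<0\le\deg_\psi K$, the claim follows.

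\emph{Step 4: monotonicity in $\phi$.} Let $\psi>\phi$ be close to $\phi$. We must show that $\Hom(\cD'^{\ge\psi},\cD'^{<\phi})=0$. After truncating, it suffices to consider a morphism $A\to B$ with $A\in\cT_\psi$, $B\in\cF_\phi$ and both objects in $\cP[\phi-\theta,\psi+\theta)\subset\cA_\phi\cap\cA_\psi$. Its image $K$ in $\cA_\psi$ lies in $\cT_\psi$ and in $\cP[\phi-\theta,\psi+\theta)$. The kernel of $K\to B$ in $\cA_\phi$ lies in $\cP[\phi-\frac12,\psi-\frac12)\subset\cF_\phi$. Hence $K\in\cF_\phi$, and $K=0$ by Step 3. Finally, Step 3 with $\psi<\phi$ is the requirement of Definition~\ref{def:structure}.
\end{proof}

\begin{cor}[Small deformations]\label{cor:small}
If $|Z'-Z|\le\epsilon m$ with $0<\epsilon\le\frac1{10}$, then there is a stability structure $\sigma'$ with central charge $Z'$, such that $d(\sigma,\sigma')\le\epsilon$ and $(1+3\epsilon)^{-1}m\le m'\le(1+3\epsilon)m$.
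\end{cor}

\begin{proof}
Take $\theta=\epsilon$ in Proposition~\ref{prop:deformation}. By subadditivity it suffices to compare the masses on objects of very small width for one of the two structures. These have width at most about $2\epsilon$ for the other one, and we use $|Z|\ge\cos(\pi w/2)\,m$.
\end{proof}

We call a family of stability structures \emph{continuous} if it is continuous for $d$ and if $Z$ varies continuously in the norm $\sup_F|Z(F)|/\|F\|$. By Lemma~\ref{lem:unique}, such a family is locally given by Corollary~\ref{cor:small}. Moreover, two continuous families over a connected space with the same central charges coincide as soon as they agree at one point.

\begin{lemma}[Variation of mass]\label{lem:variation}
Let $(\sigma_s)_{0\le s\le T}$ be a continuous family whose central charge is polynomial in $s$, and let $A\ge0$. Suppose that for each $s$ and each $A'>A$ there is $\delta>0$ with
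\[
\Re\bigl(e^{-i\pi\phi}\partial_sZ_s(F)\bigr)\ge-A'm_s(F)\qquad\text{for all }\phi\text{ and all }F\in\cP_s[\phi,\phi+\delta).
\]
Then $m_0\le e^{AT}m_T$.
\end{lemma}

\begin{proof}
Subdivide $F$ into pieces $F_j$ of small $\sigma_s$-width $h$. They have $\sigma_{s-h}$-width $O(h)$, so
\[
m_{s-h}(F_j)\le(1+O(h^2))\,|Z_{s-h}(F_j)|\le(1+A'h+O(h^2))\,m_s(F_j).
\]
By subadditivity the outer inequality holds for $F$ itself. Since $m_s(F)$ is continuous in $s$, the assertion follows.
\end{proof}

\section{Vector bundles with transcendental Chern character}\label{sect:bundles}

\subsection{Bundles over a factor}
Let $M'$ be a factor. An \emph{$M'$-bundle} on $Y$ is a holomorphic bundle of finitely generated projective right $M'$-modules, with transition functions that are holomorphic for the operator norm. Its rank is the dimension of a fibre. Chern--Weil theory with the trace of $M'$ defines its Chern character in $H^*(Y,\R)$, see \cite{Sch}. The tensor product of an $M'$-bundle and an $M''$-bundle is a bundle over the factor $M'\bar\otimes M''$, and $\ch$ is multiplicative.

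Serre's theorems hold for an $M'$-bundle $W$, with the usual proof. For $a\gg0$ the Bochner--Kodaira--Nakano inequality makes the Dolbeault Laplacian of $W\otimes R(a)$ invertible in positive degrees, uniformly for $R$ in a compact family of ordinary bundles. By the elliptic theory of Mishchenko and Fomenko \cite{MF}, the only non-zero cohomology is then $H^0$, a finitely generated projective module. Applying this to the restrictions to the fibres of a finite locally free resolution of the ideal of the diagonal, we see that $W(a)$ is globally generated. The kernel of the evaluation map is again an $M'$-bundle.

We iterate this construction and use that bundles have no cohomology in degrees above $\dim Y$. Doing the same for the dual bundle, we find that $W$ is a direct summand of iterated extensions of finitely many objects of either of the two forms
\begin{equation}\label{eq:serre}
\cO(-b_l)\otimes L_l[l]\quad(l\ge0),\qquad\qquad\cO(b'_l)\otimes L'_l[-l]\quad(l\ge0),
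\end{equation}
with $L_l$, $L'_l$ finitely generated projective over $M'$. The algebraic and analytic $\Ext$ groups between such objects agree. So we may regard $W$ as an algebraic perfect complex of $\cO_Y\otimes M'$-modules, with the same fibres and the same cohomology. By \eqref{eq:serre}, it restricts to a projective module on each affine open set. The dimensions of its cohomology modules are those of the spaces of $L^2$-harmonic forms, and the index theorem \cite{MF,Sch} gives
\begin{equation}\label{eq:RR}
\chi(E\otimes W)=\int_Y\ch(E)\ch(W)\td(Y)\qquad\text{for }E\in D^b(Y).
\end{equation}

The first step of the next proof uses Gromov's twisted group algebras \cite{Gro} and Deligne's canonical extension \cite{Del}.

\begin{prop}[Prescribed Chern characters]\label{prop:bundles}
For every sufficiently small $\eta\in\cR_+$ there are a factor $M'$ and an $M'$-bundle $W$ on $X$ with $\ch(W)=e^\eta$.
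\end{prop}

\begin{proof}
Let $\cV(Y)\subset H^*(Y,\R)$ be the span of the Chern characters of all bundles over all factors. It is a ring containing the algebraic classes.

\emph{Step 1: $\cV(X)$ contains $\cR$.} It suffices to show that $e^{[\alpha]}\in\cV(X)$ for each closed real $(1,1)$-form $\alpha$. By Artin's theorem \cite{Art}, $X$ contains an aspherical Zariski open set $U\ne\emptyset$. On its contractible universal cover there is a Hermitian holomorphic line bundle with Chern form $\alpha$. The group $\pi_1(U)$ acts projectively on this line bundle, preserving metric and connection. Let $M'$ be a factor containing the von Neumann algebra of $\pi_1(U)$ twisted by the inverse cocycle. The tensor product of the line bundle with $M'$ descends to a Hermitian $M'$-bundle $W$ of rank one on $U$, with curvature $-2\pi i\,\alpha\cdot\mathrm{id}$.

Choose a projective modification $p\colon\tilde X\to X$ with $\tilde X$ smooth, which is an isomorphism over $U$, such that $\tilde X\setminus U=\bigcup D_j$ has simple normal crossings. Locally on $\tilde X$, twisting the metric by a potential of $\alpha$ makes $W$ flat. Its local monodromies are commuting unitary operators $e^{-2\pi iT_j}$, where $0\le T_j<1$ is given by the Borel functional calculus. Multiplying flat frames by $\prod z_j^{T_j}$ extends $W$ to an $M'$-bundle on $\tilde X$, on which the connection $\nabla$ has logarithmic poles with residues $T_j$.

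Each $T_j$ is a parallel endomorphism on a tubular neighbourhood of $D_j$. Choose a form $\vartheta_j$ supported there such that $\vartheta_j-dz_j/z_j$ is smooth. Then $\nabla-\sum T_j\vartheta_j$ is a smooth connection with curvature $-2\pi i\alpha-\sum T_j\,d\vartheta_j$. The trace of a monomial in the $T_j$ is locally constant on the corresponding stratum. Hence $\ch(W)=p^*e^{[\alpha]}\cdot a$, where $a=1+\cdots$ is a real algebraic class. It follows that $p^*e^{[\alpha]}\in\cV(\tilde X)$.

The map $\xi\mapsto p_*(\xi\td(\tilde X))\td(X)^{-1}$ sends $\cV(\tilde X)$ to $\cV(X)$. To see this, resolve the structure sheaf of the graph of $p$ by vector bundles $K_l$ on $\tilde X\times X$. Given an $M'$-bundle $W'$ on $\tilde X$ and $b\gg0$, the modules $H^0(\tilde X,W'(b)\otimes K_{l,x})$ form an $M'$-bundle on $X$. Its Chern character is given by the index theorem for families, that is, by \cite{MF} over the algebra $C(X)\otimes M'$. The alternating sum over $l$ is the image of $\ch(W'(b))$, and such classes span $\cV(\tilde X)$. The projection formula now gives $e^{[\alpha]}\in\cV(X)$.

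\emph{Step 2: convexity.} The rank of a bundle can be multiplied by any positive real number, by tensoring with a module over another factor. So the set $\Gamma$ of Chern characters of bundles of rank one is convex. Let $W$ be globally generated, and let $K$ be the kernel of its evaluation map. Then $\ch(K)-\rk K=-(\ch(W)-\rk W)$. Hence $\Gamma$ contains a segment with midpoint $1$ in the direction $\ch(W)-\rk W$. These directions span the classes of rank zero in $\cV(X)$. Thus $\Gamma$ is a neighbourhood of $1$ among the classes of rank one in $\cV(X)$.
\end{proof}

The bundles just constructed need not be positively curved. Their tensor powers are, except on a part of negligible dimension.

\begin{lemma}[Asymptotic vanishing]\label{lem:vanishing}
Let $W$ be an $M'$-bundle of rank one on $X$ such that $c_1(W)$ is a K\"ahler class, and let $R$ be a vector bundle. Then $\dim H^q(R\otimes W^{\otimes k})=O(k^{-2})$ for $q>0$.
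\end{lemma}

\begin{proof}
By the $\partial\bar\partial$-lemma, we can choose a metric on $W$ whose first Chern form is a K\"ahler form. We use this form as the metric on $X$. Consider the harmonic $(n,q)$-forms with values in $K_X^{-1}\otimes R\otimes W^{\otimes k}$. Let $B(x)\ge0$ be the restriction to the diagonal of the kernel of the orthogonal projection onto them. The dimension in question is $\int_X\tr B$. As the curvature is $O(k)$, the mean value inequality gives $\|B(x)\|\le Ck^n$. The Bochner--Kodaira--Nakano identity gives $\int_X\tr(B\Theta)\le0$, where the curvature operator has the form
\[
\Theta=2\pi qk+\Theta_0+\Theta_1+\dots+\Theta_k .
\]
Here all $\Theta_j$ are uniformly bounded. For $j\ge1$, the operator $\Theta_j$ involves only the $j$-th copy of $M'$, and its partial trace over this copy vanishes. So a product of such operators has trace zero if some index occurs only once. Therefore $\tr(\Theta_1+\dots+\Theta_k)^{2p}\le C_pk^p$ for every $p$. It follows that the negative part $(\Theta-1)_-$ has trace decaying faster than any power of $k$. Finally,
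\[
\int_X\tr B\le\int_X\tr\bigl(B(\Theta-1)_-\bigr)\le Ck^n\int_X\tr(\Theta-1)_- .\qedhere
\]
\end{proof}

\subsection{Hilbert polynomials}\label{subsect:hilbert}
We now fix the K\"ahler class $\omega$. Put $W_0=\cO(1)$ and $\eta_0=c_1(W_0)$, and choose $c_0>0$ such that $\omega-c_0\eta_0$ is K\"ahler. Take a small simplex in $\cR_+$ with $\omega-c_0\eta_0$ in its interior, and rescale its vertices. We obtain small classes $\eta_1,\dots,\eta_r$ that span $\cR_+$, whose components in $H^2$ are K\"ahler, and that satisfy
\begin{equation}\label{eq:omega}
\omega=\sum_{j=0}^rc_j\eta_j\qquad\text{with all }c_j>0 .
\end{equation}
Proposition~\ref{prop:bundles} provides bundles $W_j$ with $\ch(W_j)=e^{\eta_j}$. We choose the factor $M_0$ so that they are all defined over it.

For $F\in\cD(X)$ and $k\in\N^{r+1}$ put $F\otimes W^k=F\otimes\bigotimes_jW_j^{\otimes k_j}$. Here each tensor factor is placed in a slot of its own, outside a countable set over which $F$ is defined. The result is well defined up to the action of $\fS$.

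\begin{prop}[Hilbert polynomials]\label{prop:hilbert}
For each $F\in\cD(X)$ there is a polynomial $P_F$ on $\C^{r+1}$, of degree at most $n$, such that $P_F(k)=\chi(F\otimes W^k)$ for all $k\in\N^{r+1}$. Its coefficients are bounded by $C\|F\|$. For $E\in D^b(X)$ we have
\[
P_{E\otimes\cU}(u)=\int_X\ch(E)\td(X)\,e^{\sum u_j\eta_j}.
\]
\end{prop}

The first assertion does not follow from the index theorem, since $F$ may be cut out by an unbounded idempotent. We use instead a linear tiling argument in the spirit of Elek \cite{Ele}.

\begin{lemma}\label{lem:generic}
Let $R$ be a finitely generated integral $\C$-algebra. Let $R$ act on a finite $\cU_J$-module $L$, where $J\neq\emptyset$ is countable, such that all non-zero elements act injectively. Let $s$ be a morphism of finitely generated projective $R\otimes M_0$-modules which is invertible at some closed point. Place $M_0$ in a slot outside $J$. Then $L\otimes_Rs$ becomes invertible over $\cU$.
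\end{lemma}

\begin{proof}
We first show that for every non-zero finite-dimensional subspace $V\subset R$ there is a finite submodule $A\subset L$ such that $V\otimes_\C A\to L$ is bijective. By Zorn's lemma, taking closures of unions, there is a maximal $A$ for which this map is injective. Suppose that its cokernel $L'$ is not zero. Non-zero elements of $R$ act bijectively on $L$, so a basis of $V$ gives linearly independent maps $T_1,\dots,T_d\colon L\to L'$. Choose Hilbert module structures for which they are bounded. The matrix $(\tr T_i^*T_j)$ is then positive definite.

Popa's local quantisation principle \cite[Appendix A.1]{Pop} provides, for each $\epsilon>0$, a non-zero projection $e$ in the factor of bounded endomorphisms of $L$ such that
\[
\|eT_i^*T_je-\tr(T_i^*T_j)e\|_2\le\epsilon\|e\|_2\qquad\text{for all }i,j.
\]
For small $\epsilon$, the kernel of $V\otimes eL\to L'$ thus has dimension less than $\dim(eL)/d$. So it lies in $V\otimes A_0$ for a proper finite submodule $A_0\subset eL$. Adding a complement of $A_0$ in $eL$ to $A$ contradicts maximality.

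Write the source of $s$ as $p(R\otimes M_0)^l$ for an idempotent matrix $p$, and embed the target in $(R\otimes M_0)^l$ as a direct summand. Let $V_k\subset R$ be the space of elements of degree at most $k$ in fixed generators, and let $c$ bound the degrees of $p$ and $s$. Write $L=V_k\otimes A$, and let $B$ and $\tilde L$ be the extensions of $A$ and $L$ to $\cU$. Let $\mathfrak m$ be a maximal ideal at which $s$ is invertible. The $\mathfrak m$-adic filtration of $p(R\otimes B)^l$ is separated, and $s$ is injective on the associated graded module. So $s$ is injective on $p(R\otimes B)^l$. Consequently it is injective on the submodule $p(V_{k-2c}\otimes B)^l$ of $p\tilde L^l$. This submodule has codimension at most $l\dim L\cdot(1-\dim V_{k-2c}/\dim V_k)$, which tends to zero as $k\to\infty$. Hence $L\otimes_R s$ is injective. The same argument for the dual modules proves surjectivity.
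\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hilbert}]
Say that $F$ has dimension at most $d$ if $F\otimes\cO_{H_0}\otimes\dots\otimes\cO_{H_d}=0$ for some hyperplane sections $H_i$. For $d=-1$ this means $F=0$. Every object has dimension at most $n$. We show by induction on $d$ that $\chi(F\otimes W^k)$ is a polynomial of degree at most $d$.

Put $K=F\otimes\cO_{H_1}\otimes\dots\otimes\cO_{H_d}$. Since $K\otimes\cO_{H_0}=0$, the complex $K$ is the direct image of its restriction to the affine variety $X\setminus H_0$. Its cohomology modules are therefore finite $\cU_J$-modules, for a suitable countable $J$, with an action of $R=\cO(X\setminus H_0)$.

Any non-zero module of this kind has a non-zero finite $R$-stable submodule whose annihilator $\mathfrak p$ is prime and on which $R\setminus\mathfrak p$ acts injectively: take one with maximal annihilator. Repeating this, and taking closures at limit ordinals, we filter the cohomology of $K$ by countably many such modules. Choose a closed point in each of the subvarieties $V(\mathfrak p)$ that occur.

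Fix $a>0$ such that all $W_j(a)$ are globally generated. Invertible elements are open and dense in $M_0$. By Baire's theorem there are thus morphisms $s_j\colon\cO(-a)\otimes M_0\to W_j$ and $s\colon\cO(-a)\to\cO$ that are invertible at all chosen points. Lemma~\ref{lem:generic} and the continuity of dimension give $K\otimes\cone(s_j)=0=K\otimes\cone(s)$. So $F_j=F\otimes\cone(s_j)$ and $F'=F\otimes\cone(s)$ have dimension at most $d-1$. If $e_j$ denotes the $j$-th unit vector, then
\[
\chi(F\otimes W^{k+e_j})-\chi(F\otimes W^k)=\chi(F_j\otimes W^k)-\chi(F'\otimes W^k),
\]
which completes the induction. The bound on the coefficients follows by interpolation, as $\|F\otimes W^k\|\le C_k\|F\|$ by \eqref{eq:serre}. The last formula is \eqref{eq:RR}.
\end{proof}

\section{Construction of the stability structures}\label{sect:construction}

We first need one stability structure on $\cD(X)$ that is almost invariant under $\cO(1)$. We follow Li's route from $(\PP^1)^N$ to $\PP^N$ and then to $X$, which relies on Polishchuk's induced t-structures \cite{Li,Pol}. Li starts from Liu's stability conditions on products \cite{Liu}. We start instead from quiver representations; for complex coefficients the link between the two was found in \cite{LLL}. As our categories are not noetherian, we give the proofs in full.

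\subsection{Products with a projective line}
Let $\sigma$ be a stability structure on $\cD(Y)$. For $F\in\cD(Y\times\PP^1)$ let $F_k\in\cD(Y)$ be the direct image of $F\otimes\cO_{\PP^1}(k)$. There is a triangle
\[
F_0\boxtimes\cO\to F\to F_{-1}\boxtimes\cO(-1)[1],
\]
and $\Hom(A\boxtimes\cO(-1),B\boxtimes\cO)=\Hom(A,B)^2$. So the conditions $F_0,F_{-1}\in\cD^{\ge\phi}$ and $F_0,F_{-1}\in\cD^{<\phi}$ define a t-structure, cf.~\cite{CP}. With the central charge $Z(F_0)+Z(F_{-1})$ we get the \emph{glued} stability structure.

Let $\Omega=\{\Im z<0\}\cup\{-\frac12\}$. For $z\in\Omega$ put
\[
Z_z(F)=(1+z)Z(F_0)-zZ(F_{-1}),\qquad\pi\alpha=\arg(1+z),\qquad\pi\beta=\arg(-z).
\]
Then $0\le\beta-\alpha<1$. Apply Proposition~\ref{prop:deformation} to the glued structure and $e^{-i\pi(\alpha+\beta)/2}Z_z$, with $\theta$ slightly larger than $(\beta-\alpha)/2$, and shift all phases by $(\alpha+\beta)/2$. We obtain a stability structure $\sigma\boxtimes z$ with central charge $Z_z$. Up to an arbitrarily small enlargement of the intervals on the right,
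\begin{equation}\label{eq:sandwich}
\begin{aligned}
F_0,F_{-1}\in\cP[a,b)&\ \Longrightarrow\ F\in\cP_z[a+\alpha,b+\beta),\\
F\in\cP_z[a,b)&\ \Longrightarrow\ F_0,F_{-1}\in\cP[a-\beta,b-\alpha).
\end{aligned}
\end{equation}
In particular, nearby pairs $(\sigma,z)$ give structures whose distance is bounded by a constant less than one. Comparing with Corollary~\ref{cor:small} by means of Lemma~\ref{lem:unique}, we see that $\sigma\boxtimes z$ depends continuously on $(\sigma,z)$.

\begin{lemma}[Twisting]\label{lem:twist}
\emph{(a)} If $\Im z<0$, then $\otimes\,\cO_{\PP^1}(1)$ transforms $\sigma\boxtimes z$ into $\sigma\boxtimes(z-1)$.

\emph{(b)} Let $\Re z=-\frac12$, $x\in\PP^1$ and $F\in\cP_z[a,b)$. Then $F\otimes\cO_{Y\times x}\in\cP_z[a,b+1)$ and $F\otimes\cO_{\PP^1}(-1)\in\cD_z^{<b}$.
\end{lemma}

\begin{proof}
(a) The central charges agree, so by continuity we may take $z=-i\epsilon$ with $\epsilon$ small. We ignore errors in phases that tend to zero with $\epsilon$. Then $(\alpha,\beta)=(0,\frac12)$ for $z$, and $(\alpha,\beta)=(-\frac12,0)$ for $z-1$. Let $F\in\cP_z[a,b)$.

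The object $A\boxtimes\cO(-1)[1]$ has components $(F_0,F_{-1})=(0,A)$. So it lies in $\cD_z^{\ge\phi+1/2}$ if $A\in\cD^{\ge\phi}$. Since $\Hom(A\boxtimes\cO(-1),F)=\Hom(A,F_1)$, we get $F_1\in\cD^{<b+1/2}$.

Next we claim that $A\boxtimes\cO(-2)[1]\in\cD_z^{<a}$ if $A\in\cD^{<a-1/4}$. Its components are $(A,A^2)$. By Proposition~\ref{prop:deformation}, it suffices to consider non-zero subobjects $K$ of its cohomology in the glued heart centred at $a-\frac14$, with phases in $[a-0.55,a-\frac14)$. The natural map $K_{-1}\to K_0^2$ is injective, so $|Z(K_{-1})|\le C|Z(K_0)|$. Hence $Z_z(K)=(1+O(\epsilon))Z(K_0)$, and $\deg_aK<0$. This proves the claim. Since $\Hom(F,A\boxtimes\cO(-2)[1])=\Hom(F_0,A)$, we get $F_0\in\cD^{\ge a-1/4}$.

Now $F_1=\cone(F_{-1}\to F_0^2)$. With \eqref{eq:sandwich} we find $F_0,F_1\in\cP[a-\frac14,b+\frac12)$, and therefore $F\otimes\cO_{\PP^1}(1)\in\cP_{z-1}[a-\frac34,b+\frac12)$. Lemma~\ref{lem:unique} applies.

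(b) Write $z=-\frac12-iy$, so that $\alpha+\beta=0$. On the glued heart centred at $\phi$ we have
\[
\deg_\phi K=\tfrac12\Im\bigl(e^{-i\pi\phi}(Z(K_0)+Z(K_{-1}))\bigr)-y\bigl(\ell(K_0)-\ell(K_{-1})\bigr),
\]
where $\ell=\Re(e^{-i\pi\phi}Z)\ge0$. A subobject $K$ of $A\boxtimes\cO_x$ has $\ell(K_{-1})\le\ell(K_0)$, and a quotient satisfies the opposite inequality. So $A\mapsto A\boxtimes\cO_x$ maps $\cD^{\ge\phi}$ to $\cD_z^{\ge\phi}$ and $\cD^{<\phi}$ to $\cD_z^{<\phi}$. Its left and right adjoints are $F\mapsto F|_x$ and $F\mapsto F|_x[-1]$. Hence $F|_x\in\cP[a,b+1)$, which gives the first assertion. The second follows from the triangle $F\otimes\cO_{Y\times x}[-1]\to F\otimes\cO_{\PP^1}(-1)\to F$.
\end{proof}

\subsection{An ample polarisation}
For a stability structure $\sigma$, let $\rho(\sigma)$ be the distance between $\sigma$ and its transform under $\otimes\,\cO(1)$.

\begin{prop}[Initial structure]\label{prop:initial}
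For every $\epsilon>0$ there is an $\fS$-invariant stability structure $\sigma^0$ on $\cD(X)$ with $\rho(\sigma^0)<\epsilon$ and
\[
Z^0(F)=\sum_j\nu_jP_F\bigl((z-j)e_0\bigr),
\]
for some $z\in\C$ and finitely many $\nu_j\ge0$ with sum one.
\end{prop}

\begin{proof}
Let $\iota\colon X\to\PP^N$ be the embedding given by $\cO(1)$, and let $f\colon(\PP^1)^N\to\PP^N$ be the quotient by the symmetric group.

\emph{Step 1: $(\PP^1)^N$.} On the category $\cD$ of a point, take the Euler characteristic as central charge and give finite modules the phase zero. Iterating the product construction yields a continuous family of stability structures on $\cD((\PP^1)^N)$, parametrised by $\Omega^N$. Its central charge is the polynomial interpolating $\chi(F\otimes\cO(z_1,\dots,z_N))$. The member at $(-\frac12,\dots,-\frac12)$ is symmetric, so the whole family is equivariant under permutations of the factors. Thus Lemma~\ref{lem:twist} applies to each factor.

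For $y\ge0$ let $\sigma_y$ be the member with all $z_j=-\frac12-iy$. If $D_j$ is a fibre of the $j$-th projection, then $\partial_yZ_y(F)=-i\sum_jZ_y(F\otimes\cO_{D_j})$. By Lemma~\ref{lem:twist}(b), the hypothesis of Lemma~\ref{lem:variation} holds with $A=0$. Therefore $|Z_{y'}(F)|\le m_y(F)$ for $0\le y'\le y$. Markov's inequality for polynomials of degree $N$ gives $|\partial_y^kZ_y|\le Cy^{-k}m_y$. So replacing each $z_j$ by $z_j-s$, with $0\le s\le1$, changes the central charge by at most $Cm_y/y$ for large $y$. By Corollary~\ref{cor:small} and Lemma~\ref{lem:twist}(a), tensoring with $f^*\cO(1)$ moves $\sigma_y$ by at most $C/y$.

\emph{Step 2: $f^*f_*$ preserves $\cD_y^{<\phi}$.} Let $f_k$ be the quotient by the permutations of the first $k$ factors, and put $T_k=f_k^*f_{k*}$. We argue by induction on $k$. The fibre square of the addition map $\PP^{k-1}\times\PP^1\to\PP^k$ is the divisor $\{(D,x,x'):x'\in D+x\}$ in $\PP^{k-1}\times\PP^1\times\PP^1$. It is the sum of $\Delta=\{x'=x\}$ and $\Delta'=\{x'\in D\}$. The sequence $0\to\cO_\Delta(-\Delta')\to\cO_{\Delta+\Delta'}\to\cO_{\Delta'}\to0$ exhibits $T_kF$ as an extension of two objects.

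The first is $T_{k-1}F$ twisted by a line bundle of non-positive multidegree. To describe the second, let $g\colon\PP^{k-2}\times\PP^1\times\PP^1\to\PP^{k-1}\times\PP^1$ add the first two entries, and let $s$ exchange the $(k-1)$-st and the $k$-th factor. The second object is $f_{k-1}^*g_*s^*g^*f_{k-1*}F$. It is a direct summand of $T_{k-1}s^*T_{k-1}F$, because $\cO$ is a direct summand of $f_{k-2*}\cO$. By Lemma~\ref{lem:twist}(b) and induction, both objects lie in $\cD_y^{<\phi}$ if $F$ does.

\emph{Step 3: $\PP^N$.} We claim that for each $y$ there is a stability structure on $\cD(\PP^N)$ with central charge $Z_y\circ f^*$, such that $f^*$ preserves all $\cD^{\ge\phi}$ and $\cD^{<\phi}$.

For $y=0$, the t-structures upstairs are defined by the cohomological degrees of the complexes $R\Gamma(F\otimes\cO(-e))$ with $e\in\{0,1\}^N$. By the K\"unneth formula and Horrocks' criterion, $f_*\cO(-e)$ is a sum of line bundles $\cO(-j)$ with $0\le j\le N$. All of these occur, since the $f_*\cO(-e)$ generate $D^b(\PP^N)$. So the standard t-structure for modules over the Beilinson algebra has the required property. It restricts to $\cD(\PP^N)$ because finite modules form an abelian category.

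On a compact interval of values of $y$ we can proceed in steps of fixed size. Assume the claim for $y$, and deform both structures to a nearby $y'$ by Corollary~\ref{cor:small}. By the description in Proposition~\ref{prop:deformation}, the functor $f^*$ reflects the new categories $\cD^{\ge\phi}$ and $\cD^{<\phi}$. Step 2 then shows that $f_*$ preserves $\cD^{<\phi}$, so that $f^*$ preserves $\cD^{\ge\phi}$. Let $f_!$ be the left adjoint of $f^*$. Then $f^*f_!$ is left adjoint to $f^*f_*$, so it preserves $\cD^{\ge\phi}$. Hence $f_!$ preserves $\cD^{\ge\phi}$, and $f^*$ preserves $\cD^{<\phi}$. This proves the claim.

\emph{Step 4: $X$.} The ideal sheaf $\cI$ of $X$ has a finite resolution by sums of line bundles. For large $y$, Step 1 therefore shows that $\otimes\,\cI[1]$ preserves each $\cD^{\ge\phi}$ on $\PP^N$. We claim that the preimages of $\cD^{\ge\phi}$ and $\cD^{<\phi}$ under $\iota_*$ form a t-structure.

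Let $F\in\cD(X)$, let $A\to\iota_*F\to B$ be the truncation triangle at $\phi$, and put $F^{(1)}=\cone(\iota^*A\to F)$. There is a triangle $A\otimes\cI[1]\to B\to\iota_*F^{(1)}$, whose first map vanishes. Iterating, we obtain morphisms $F\to F^{(1)}\to F^{(2)}\to\cdots$ with
\[
\iota_*F^{(k)}\cong B\oplus A\otimes\cI^{\otimes k}[2k].
\]
For large $k$ the cohomology sheaves of the two summands lie in disjoint ranges of degrees. So a standard truncation $B'$ of $F^{(k)}$ satisfies $\iota_*B'\cong B$. It belongs to $\cD(X)$, since all $R\Gamma(B'(a))$ have finite total cohomology. The morphism $F\to B'$ gives the required triangle.

Suppose now that $B=0$ and that $\iota_*F'\in\cD^{<\phi}$. By adjunction, every morphism $F\to F'$ factors through all $F^{(k)}$. These lie in arbitrarily negative standard degrees, so the morphism is zero. This proves the claim.

Since $\|F\|$ and $\|f^*\iota_*F\|$ are comparable, we obtain a stability structure with central charge $Z_y(f^*\iota_*F)/N!$. This has the stated form, because $f_*\cO$ is a sum of $N!$ line bundles. All steps of the construction commute with $\fS$, and $\rho\le C/y$.
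\end{proof}

\subsection{Moving into the K\"ahler cone}\label{subsect:flow}
All central charges below are $\fS$-invariant. Hence all stability structures obtained from $\sigma^0$ by Proposition~\ref{prop:deformation} will be $\fS$-invariant as well. By \eqref{eq:serre}, there is a constant $C$, depending only on the bundles $W_j$, such that any stability structure with $\rho(\sigma)<\epsilon$ satisfies
\begin{equation}\label{eq:shift}
\cP[a,b)\otimes W_j\subset\cP[a-C\epsilon,b+C\epsilon).
\end{equation}
For $R\ge n$, and with the weights $\nu_j$ of Proposition~\ref{prop:initial}, define the averaged Hilbert polynomial
\[
Q_F(u)=\frac1{(R+1)^{r+1}}\sum_{k\in\{0,\dots,R\}^{r+1}}\ \sum_j\nu_jP_F(u+k-je_0).
\]
It satisfies $Q_{F\otimes W^k}(u)=Q_F(u+k)$. The constants in Lemmas~\ref{lem:start}--\ref{lem:doubling} do not depend on $R$.

\begin{defi}
A stability structure $\sigma$ on $\cD(X)$ is \emph{$S$-regular at $u\in\C^{r+1}$} if $Z(F)=Q_F(u)$, $\rho(\sigma)\le\frac12$, and
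\[
|\partial^aQ_F(u)|\le S^{-|a|}m(F)
\]
for all $F$ and all multi-indices $a$.
\end{defi}

Let $\sigma$ be $S$-regular at $u$. For $|u'-u|\le S$, Taylor's formula gives $|Q_F(u')-Q_F(u)|\le C|u'-u|\,m(F)/S$. So Corollary~\ref{cor:small} deforms $\sigma$ over a ball of radius proportional to $S$. For large $S$, Lemma~\ref{lem:unique} identifies the deformation at $u-e_0$ with the transform of $\sigma$ under $\otimes\,\cO(1)$. Consequently,
\begin{equation}\label{eq:improve}
\rho(\sigma)<C/S\qquad\text{and}\qquad\tfrac12m(F)\le m(F(1))\le2m(F).
\end{equation}

\begin{lemma}[Existence of regular structures]\label{lem:start}
For every $S$ there are $R$, a point $u^0$ and an $\fS$-invariant stability structure that is $S$-regular at $u^0$.
\end{lemma}

\begin{proof}
Given $R$, take $\sigma^0$ as in Proposition~\ref{prop:initial} and put $u^0=ze_0$. By \eqref{eq:shift} we may choose $\epsilon$ so small that $\otimes\,W^k$ changes phases by at most $\frac1{10}$ for all $k\in\{0,\dots,R\}^{r+1}$. If $F$ has $\sigma^0$-width at most $\frac3{10}$, the numbers $Z^0(F\otimes W^k)$ lie in a sector of angle $\pi/2$. So the mean of their absolute values is at most $2|Q_F(u^0)|$. Since $k=0$ is among the indices, Proposition~\ref{prop:deformation} applies to $F\mapsto Q_F(u^0)$ with $\theta=\frac18$. It gives a structure $\sigma$ with $\rho(\sigma)\le\frac14+\epsilon$.

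The derivatives of order $|a|$ of a polynomial of degree at most $n$ are bounded on $[0,R]^{r+1}$ by $CR^{-|a|}$ times the mean of its absolute values at the lattice points. Here $C$ is independent of $R$, by the equivalence of norms on a finite-dimensional space and the convergence of Riemann sums. Apply this to the polynomial $k\mapsto Z^0(F\otimes W^k)$, where $F$ has small $\sigma$-width. We obtain $|\partial^aQ_F(u^0)|\le CR^{-|a|}|Q_F(u^0)|$. Subdividing arbitrary objects shows that $\sigma$ is $R/C$-regular.
\end{proof}

The following lemma is where the K\"ahler condition enters.

\begin{lemma}[Positivity]\label{lem:positivity}
Let $\sigma$ be $S$-regular at $u$, with $S$ large. Then for all $j$, all $\phi$ and all $F\in\cP[\phi,\phi+1/S)$ we have
\[
\Im\bigl(e^{-i\pi\phi}\partial_jQ_F(u)\bigr)\ge-CS^{-3/2}m(F).
\]
\end{lemma}

\begin{proof}
Put $k=\lceil\sqrt S\rceil$ and $F'=F\otimes W_j^{\otimes k}$. By \eqref{eq:diagonal}, applied to $W_j^{\otimes k}$, the object $F'$ is a direct summand of an iterated extension of the objects
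\[
F(-a_l)\otimes H^q(R_l\otimes W_j^{\otimes k})[l-q].
\]
By \eqref{eq:improve}, those with $q=0$ lie in $\cD^{\ge\psi}$ for some $\psi=\phi-C/S$. The function $h_{\psi-1}$ vanishes on them. By Lemma~\ref{lem:vanishing} and \eqref{eq:improve}, the others have mass at most $Ck^{-2}m(F)$. Hence $h_{\psi-1}(F')\le Cm(F)/S$.

By \eqref{eq:shift}, the phases of $F'$ differ from $\phi$ by $O(k/S)$. So $F'\in\cP[\psi-1,\psi+1)$, and
\[
\Im\bigl(e^{-i\pi\psi}Q_F(u+ke_j)\bigr)=h_\psi(F')-h_{\psi-1}(F')\ge-Cm(F)/S .
\]
On the other hand, $\Im(e^{-i\pi\psi}Q_F(u))\le Cm(F)/S$, and regularity gives
\[
|Q_F(u+ke_j)-Q_F(u)-k\,\partial_jQ_F(u)|\le Ck^2S^{-2}m(F)\le Cm(F)/S .
\]
Dividing by $k$ proves the assertion with $\psi$ in place of $\phi$. Replacing $\psi$ by $\phi$ costs at most $CS^{-2}m(F)$.
\end{proof}

Let $c=(c_0,\dots,c_r)$ be as in \eqref{eq:omega}.

\begin{lemma}[Doubling]\label{lem:doubling}
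There are constants $A$, $C_A$ and $S_0$ with the following property. Every structure $\sigma$ that is $S$-regular at $u$, with $S\ge S_0$, extends to a continuous family of $S/C_A$-regular structures at the points $u-itc$, $0\le t\le AS$. Its last member is $2S$-regular.
\end{lemma}

\begin{proof}
Let $A\ge1$, to be chosen below, and consider the box
\[
\Pi=\{w\in\R^{r+1}:0\le w_j\le ASc_j\}.
\]
Suppose that for some $s\in[0,1]$ we have extended $\sigma$ to a continuous family $(\sigma_w)_{w\in s\Pi}$ with central charges $Q_F(u-iw)$, such that
\begin{equation}\label{eq:bootstrap}
m_w\ge\tfrac12m_0\qquad\text{and}\qquad\rho(\sigma_w)\le\tfrac12 .
\end{equation}
By Taylor expansion at $u$, each $\sigma_w$ is then $S/C_A$-regular, where $C_A$ does not depend on $S$.

Let $w\le w'$ componentwise. Along the segment from $w$ to $w'$, the derivative of the central charge is $-i\sum(w'_j-w_j)\partial_jQ_F$. Lemmas~\ref{lem:positivity} and \ref{lem:variation} give
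\begin{equation}\label{eq:monotone}
m_w\le\exp\bigl(CAS\,(S/C_A)^{-3/2}\bigr)\,m_{w'}\le\tfrac32m_{w'},
\end{equation}
provided that $S_0$ is large in terms of $A$. In particular $m_w\ge\frac23m_0$. Also $\rho(\sigma_w)\le\frac14$, by \eqref{eq:improve}. So both inequalities in \eqref{eq:bootstrap} hold with room to spare. By Corollary~\ref{cor:small}, each $\sigma_w$ deforms over a ball of uniform radius on which they remain valid. These deformations agree on overlaps by Lemma~\ref{lem:unique}. Hence $s$ can be increased by a fixed amount, and the family extends over all of $\Pi$.

Let $w'=ASc$ be the top corner. By \eqref{eq:monotone} we have $|Q_F(u-iw)|\le\frac32m_{w'}(F)$ on the whole box. Since all $c_j$ are positive, Markov's inequality gives
\[
|\partial^aQ_F(u-iw')|\le C_1(AS)^{-|a|}m_{w'}(F),
\]
with $C_1\ge1$ depending only on $n$ and $c$. It remains to take $A=2C_1$.
\end{proof}

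\begin{prop}[Existence with coefficients]\label{prop:existence}
There are $t_0,\varepsilon>0$ and a continuous family of $\fS$-invariant stability structures on $\cD(X)$ with central charges $P_F(b-itc)$, for $t\ge t_0$ and $b\in\C^{r+1}$ with $|b|\le\varepsilon t$. They satisfy $\rho\le\frac14$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:start} with $S=S_0$, and then apply Lemma~\ref{lem:doubling} repeatedly. We obtain a continuous path $(\sigma_t)_{t\ge0}$ such that $\sigma_t$ is $(1+t)/C$-regular at $u^0-itc$.

The polynomial $Q_F$ is the convolution of $P_F$ with a fixed probability measure. On polynomials of degree at most $n$, the inverse of this convolution is a differential operator with constant coefficients and constant term one. Hence for $|b|\le\varepsilon t$, Taylor's formula and regularity give
\[
|P_F(b-itc)-Q_F(u^0-itc)|\le C(\varepsilon+t^{-1})\,m_t(F).
\]
For small $\varepsilon$ and large $t$, we conclude by Corollary~\ref{cor:small} and \eqref{eq:improve}.
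\end{proof}

\section{Descent and properties of the stability conditions}\label{sect:properties}

\subsection{Descent of modules}
The transition operators that occur in descent from $\cU$ to $\C$ are unbounded, so they cannot be averaged. We replace the average by a median. Its defining equation is one of P\'alfia's generalised Karcher equations \cite{Pal}, which we have to solve without any integrability assumption.

\begin{lemma}[Medians]\label{lem:median}
Let $M'\subset M''$ be factors, and let $\EE\colon M''\to M'$ be the trace preserving conditional expectation. For every positive invertible operator $k$ affiliated with $M''$ there is a unique positive invertible operator $h$ affiliated with $M'$ such that
\begin{equation}\label{eq:median}
\EE\bigl((1+h^{1/2}k^{-1}h^{1/2})^{-1}\bigr)=\tfrac12 .
\end{equation}
If $a$ is invertible and affiliated with $M'$, then the median of $a^*ka$ is $a^*ha$.
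\end{lemma}

\begin{proof}
Replacing $(h,k)$ by $(a^*ha,a^*ka)$ conjugates $T=h^{1/2}k^{-1}h^{1/2}$ by a unitary element of $M'$, namely the polar part of $h^{1/2}a$. So equation \eqref{eq:median} is preserved.

\emph{Uniqueness.} We may assume that the two solutions are $1$ and $b^{-1}$, so that $T=k^{-1}$. Let $p$ be the spectral projection of $b$ for $(0,1)$, and suppose that $p\ne0$. Put $b_1=pb$, and let $T_1$ be the Schur complement of $T+(1-p)$ on the range of $p$. It is positive and invertible there. Since $b\ge b_1+(1-p)$, we have
\begin{align*}
\tfrac12\tr p&=\tr\bigl(p\,b^{1/2}(b+T)^{-1}b^{1/2}\bigr)\le\tr\bigl(b_1^{1/2}(b_1+T_1)^{-1}b_1^{1/2}\bigr)\\
&=\tr p-\tr\bigl(T_1^{1/2}(b_1+T_1)^{-1}T_1^{1/2}\bigr)\\
&<\tr p-\tr\bigl(T_1^{1/2}(p+T_1)^{-1}T_1^{1/2}\bigr)=\tr\bigl(p(1+T)^{-1}\bigr)=\tfrac12\tr p .
\end{align*}
This contradiction shows that $b\ge1$. By symmetry, $b=1$.

\emph{Existence.} Suppose first that $\lambda\le k\le\mu$ for positive scalars $\lambda,\mu$. Equation \eqref{eq:median} says that $h$ is fixed by the order preserving map $h\mapsto2\,\EE((h^{-1}+k^{-1})^{-1})$. This map preserves the interval $[\lambda,\mu]$, and the iterates of $\lambda$ increase to a fixed point. The construction shows that $h$ is monotone in $k$.

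Put $g(x)=x/(1+x)$, and let $p$ be the spectral projection of $h$ for $(0,s]$. Jensen's inequality gives
\[
\tfrac12\tr p=\tr(p\,g(T))\le\tr g(pTp)\le\tr g(sk^{-1}).
\]
The same estimate holds for $(h^{-1},k^{-1})$, which also satisfies \eqref{eq:median}.

For general $k$, truncate its spectrum to $[\lambda,\mu]$, where $\lambda\le1\le\mu$. By these estimates, the resulting medians and their inverses are bounded in measure, uniformly in $\lambda$ and $\mu$. Let first $\lambda\to0$ and then $\mu\to\infty$. The medians converge monotonically, hence in measure, to an invertible solution.
\end{proof}

\begin{prop}[Descent of modules]\label{prop:descent}
Let $L$ be a finite $\cU$-module with a semilinear action of $\fS$, such that each element is fixed by $\fS_J$ for some countable $J$. Then $L=L^\fS\otimes_\C\cU$.
\end{prop}

\begin{proof}
Choose a countable $J$ and an isomorphism $L\cong e\,\cU^l$, such that $e$ is a projection over $M_J$ and $\fS_J$ acts on the coordinates. A \emph{metric} on $L$ is a positive non-degenerate $\cU$-valued Hermitian form. Let $K$ be a countable set containing a translate of $J$. By Lemma~\ref{lem:median}, every metric $k$ has a median $h_K$ over $M_K$. This is a metric fixed by $\fS_K$, and it does not depend on the choice of coordinates over $\cU_K$.

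Let $J,J',J''$ be pairwise disjoint translates of $J$, and let $k$ be a metric fixed by $\fS_{J'}$. The conditional expectations onto $M_J$ and onto $M_{J\cup J''}$ agree on $M_{J\cup J'}$. Uniqueness gives $h_J=h_{J\cup J''}$, and likewise $h_{J''}=h_{J\cup J''}$. So $h=h_J$ is fixed by $\fS_J$ and by all these groups $\fS_{J''}$. Together they generate $\fS$. Thus $h$ is invariant, and $\fS$ acts unitarily on the Hilbert space $\cH=\{v\in L:\tr h(v,v)<\infty\}$. Write $\cH_K$ for the subspace fixed by $\fS_K$.

For $v\in\cH_J$, consider translates $gv$ such that the sets $gJ$ are pairwise disjoint. Any two of them have the same inner product. Hence their Ces\`aro means converge to a vector $\bar v$ that is independent of all choices, and therefore invariant. Moreover, $\langle w,gv\rangle=\langle w,\bar v\rangle$ whenever $w\in\cH_J$ and $gJ\cap J=\emptyset$.

Suppose that $\cH^\fS=0$. Then $\cH_J\perp\cH_{J'}$. Let $w\in\cH_J$, $w'\in\cH_{J'}$, $a\in M_J$ and $a'\in M_{J'}$. As $M_J$ and $M_{J'}$ commute,
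\[
\langle wa',w'a\rangle=\langle wa^*,w'a'^*\rangle=0 .
\]
Both the vectors $wa'$ and the vectors $w'a$ span dense subspaces of $\cH_{J\cup J'}$. So $L=0$.

If $L\ne0$, there is thus an invariant vector $v\ne0$. The invariant operator $h(v,v)$ is a positive scalar, so $v\,\cU$ is free of rank one. We pass to its orthogonal complement and conclude by induction on the integer part of $\dim L$.
\end{proof}

\subsection{Descent of stability structures}

\begin{prop}[Descent]\label{prop:scalar}
Every $\fS$-invariant stability structure on $\cD(X)$ induces, via $E\mapsto E\otimes\cU$, a locally finite stability condition on $D^b(X)$. Its semistable objects satisfy $\sum_q\dim\Ext^q(G,E)\le C|Z(E)|$.
\end{prop}

\begin{proof}
Let $E\in D^b(X)$ and $F=\tau_{\ge\phi}(E\otimes\cU)$. By uniqueness of truncations, $\fS$ acts semilinearly on $\Hom(A\otimes\cU,F)$, functorially in $A\in D^b(X)$. The morphism $F\to E\otimes\cU$ and any given element of this module are defined over a countable set of slots. So Proposition~\ref{prop:descent} applies. It shows that $A\mapsto\Hom(A\otimes\cU,F)^\fS$ is a cohomological functor of finite type on $D^b(X)$.

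By the theorem of Bondal and Van den Bergh \cite{BvdB}, every such functor is representable. Let $E'$ represent it. The universal element $E'\otimes\cU\to F$ induces an isomorphism on $\Hom(A\otimes\cU,-)$ for all $A$, so it is an isomorphism. Its composite with $F\to E\otimes\cU$ is invariant, and hence comes from a morphism $E'\to E$. Since $\Hom(A\otimes\cU,B\otimes\cU)=\Hom(A,B)\otimes\cU$, all the t-structures descend to $D^b(X)$.

A non-zero object of $D^b(X)$ has $\|E\otimes\cU\|\ge1$. So the number of non-zero pieces in a subdivision of $E$ is at most $Cm(E\otimes\cU)$. A subdivision with the maximal number of non-zero pieces is a Harder--Narasimhan filtration for the slicing $\cP(\phi)=\bigcap_{\delta>0}\cP[\phi,\phi+\delta)$. The inequality is part of Definition~\ref{def:structure}, and it implies local finiteness.
\end{proof}

\subsection{Skyscraper sheaves}

\begin{lemma}[Stability of points]\label{lem:points}
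Let $\sigma$ be a locally finite stability condition on $D^b(X)$ such that $\otimes\,\cO(1)$ changes phases by at most $\frac12$. Then every skyscraper sheaf $\cO_x$ is $\sigma$-stable.
\end{lemma}

\begin{proof}
By the Koszul complex, $\cO(1)$ is an iterated extension of objects $\cO(-j)[j]$ with $j\ge0$. Hence $\otimes\,\cO(1)$ does not decrease phases.

Let $A\to\cO_x$ be the first Harder--Narasimhan factor, of phase $\phi$. Let $s$ be a section of $\cO(1)$ with $s(x)\ne0$. The morphism $A(1)\to\cO_x(1)\cong\cO_x$ factors through $A$, so $s\colon A\to A(1)$ is split injective. For each cohomology sheaf $\cF$ of $A$, it follows that $s$ is injective on $\cF(1)$ and that $\cF(1)/s\cF$ is a direct summand of $\cF(1)$. This summand is killed by $s$, so it is zero. Thus $s\colon A\to A(1)$ is an isomorphism.

Twist a Jordan--H\"older filtration of $A$ by $\cO(1)$. The twisted factors have phases in $[\phi,\phi+\frac12]$, and their central charges add up to $Z(A)$. So they are semistable of phase $\phi$. As $A(1)\cong A$, a comparison of lengths shows that they are stable. Consequently $s\colon A_1\to A_1(1)$ is an isomorphism for the first factor $A_1\subset A$. Since $s$ was arbitrary, $A_1$ is supported at $x$. A stable object has no negative self-extensions and only scalar endomorphisms, so $A_1$ is a shift of $\cO_x$.
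\end{proof}

\begin{proof}[Proof of the Theorem]
The classes $\eta_j$ span $\cR_+$. So we can choose $b\in\C^{r+1}$, depending affinely on $\gamma$, such that $\sum b_j\eta_j=\gamma-\log\td(X)$. By Proposition~\ref{prop:hilbert} and \eqref{eq:omega},
\[
P_{E\otimes\cU}(b-itc)=\int_Xe^{\gamma-it\omega}\ch(E).
\]
After adjusting $t_0$ and $\varepsilon$, Propositions~\ref{prop:existence} and \ref{prop:scalar} give a continuous family of locally finite stability conditions on $D^b(X)$ with these central charges. The coefficients of $P_{E\otimes\cU}$ determine $v(E)$ linearly, so $|v(E)|\le C\|E\otimes\cU\|$. This proves \eqref{eq:support}.

By the proof of Lemma~\ref{lem:twist}(b), skyscraper sheaves have phase zero on $(\PP^1)^N$, and hence also for $\sigma^0$. Each structure of Section~\ref{subsect:flow} is reached from $\sigma^0$ by finitely many steps of length less than $\frac12$, through structures with $\rho\le\frac12$. At every stage $\cO_x$ is stable by Lemma~\ref{lem:points}, and it has central charge one. So its phase remains zero. Changing the sign of the central charge and adding one to all phases completes the proof.
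\end{proof}

\end{document}
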